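\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\dH}{d_{\mathrm{Hofer}}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Torsion in Floer homology and Hofer flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hamiltonian group of every closed symplectic manifold has infinite Hofer diameter. In every dimension other than four, we show that it contains an isometric copy of the group of compactly supported smooth functions on an interval. This extends the theorem of Polterovich and Shelukhin on the two-sphere. The proofs use a construction inside Darboux balls which separates spectral invariants in characteristic zero from those in positive characteristic.
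\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Overview}
Let $(M^{2n},\omega)$, $n\ge1$, be a closed connected symplectic manifold. Write $\phi_H^t$ for the flow of a Hamiltonian $H$, and $\phi_H=\phi_H^1$. Hofer's bi-invariant metric on $\Ham(M)$ is given by
\[\dH(\phi,\id)=\inf_{\phi_H=\phi}\|H\|,\qquad \|H\|=\int_0^1\max_M|H_t|\,dt,\]
where $H$ ranges over Hamiltonians of zero mean. Two basic questions are whether this metric is always unbounded \cite[Problem 20]{MS17}, and which flats it contains.

The known answers rely on special features of $M$, such as its fundamental group, its quantum homology, or its Lagrangian submanifolds. We use a mechanism that is present in every Darboux ball of dimension at least four. There we build Hamiltonians which look like one function to Floer theory over $\Q$, and like another to Floer theory over $\F_\ell$. After patching over $M$, the discrepancy forces long-lived $\ell$-torsion in filtered Floer homology. The lifetime of this torsion bounds Hofer's norm from below.

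For semipositive $M$, and hence whenever $\dim M\le6$, we use classical Floer theory only. For other $M$ we rely on the Floer theory over $\Z$ of Bai and Xu \cite{BX}.

\subsection{Flats in Hofer's geometry}
Let $I$ be an open interval.

\begin{thm}\label{flats}
If $\dim M\ne4$, there is a group homomorphism $\Phi:C_c^\infty(I)\to\Ham(M)$ with
\[\dH(\Phi(h_1),\Phi(h_2))=|h_1-h_2|_{C^0}\qquad\text{for all }h_1,h_2.\]
\end{thm}

For $M=S^2$ this is the main theorem of Polterovich and Shelukhin \cite{PS}; see also \cite{CGHS}, and \cite{PS26} for recent non-abelian results on the sphere. For other surfaces it follows from known facts (cf.\ \cite{Py}). The new content is the case $\dim M\ge6$. As in \cite{PS}, it follows that every separable metric space embeds quasi-isometrically into $\Ham(M)$.

Usher \cite{U13} found infinite-dimensional quasi-flats when $M$ carries a non-constant autonomous Hamiltonian all of whose contractible periodic orbits are constant. Two more recent works are closest to ours. Kawamoto and Shelukhin \cite{KS} used a change of coefficients to embed $\R^2$ quasi-isometrically into $\Ham(\mathbb CP^n)$, $n\ge2$, and introduced a torsion depth, of which ours is a variant. Jo and Kang \cite{JK} obtained infinite-dimensional quasi-flats for a class of monotone manifolds including these projective spaces, using hypersurfaces that are heavy over $\Z$.

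\subsection{The diameter}
In dimension four we do not obtain infinite-dimensional flats in general, but we do settle the question of the diameter.

\begin{thm}\label{diam}
For every $M$ there are $\phi\in\Ham(M)$ and $\delta>0$ such that $\dH(\phi^m,\id)\ge\delta m$ for all $m\ge1$. If $\dim M\ge4$, the same holds for the spectral norm over $\Z$.
\end{thm}

Earlier cases include $S^2$ \cite{P98}, symplectically aspherical manifolds \cite{Sch,Os}, and manifolds satisfying conditions on their quantum homology \cite{McD}; see \cite{JK} for a longer list. Unboundedness of the spectral norm over $\Z$ was conjectured in \cite{JK}.

Our local models were suggested by the use of Moore spaces in the work of Abouzaid--Seidel \cite{AS} and Lazarev--Sylvan \cite{LS}, and by Viterbo's homogenization \cite{Vh}.

\medskip\noindent{\sc Organization of the paper:}
Section \ref{s:inv} lists the properties of our invariants, and Section \ref{s:hofer} deduces Theorems \ref{flats} and \ref{diam} from them. Section \ref{s:floer} contains the Floer-theoretic arguments. Section \ref{s:gf} prepares the local constructions, which are carried out in Sections \ref{s:four} and \ref{s:six}. Section \ref{s:further} states what remains open.

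\section{Spectral invariants and torsion depth}\label{s:inv}

Fix a prime $\ell$ such that $H_*(M;\Z)$ has no $\ell$-torsion. Let $R=\Z_{(\ell)}$, and let $\K$ denote $\Q$ or $\F_\ell$. In subscripts we write $\ell$ for $\F_\ell$. Hamiltonians are no longer normalized, and a product of Hamiltonian maps carries the composite Hamiltonian. Signs and actions are as in \cite{PS}.

For non-degenerate $H$, the complex $CF(H)$ consists of sums of capped orbits with finitely many terms above each action level. It is a module over the Novikov ring $\Lambda$. For arbitrary $H$ put
\[U^a(H)=\varinjlim H_*(CF^{<a}(K)),\qquad V^a(H)=\varinjlim H_*(CF(K)/CF^{<a}(K)),\]
where the non-degenerate Hamiltonians $K>H$ decrease to $H$. We use the following standard package, with coefficients in $\Z$, $R$ or $\K$. See \cite{MS12} for semipositive $M$, and \cite{BX} in general (the filtered theory is in Theorems K and L there).

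\begin{itemize}
\item[(F1)] For $G\ge H$ there are filtered continuation maps $CF(G)\to CF(H)$, functorial up to filtered homotopy. The modules of any $G$ and $H$ are $\|G-H\|$-interleaved.
\item[(F2)] The PSS map identifies $HF(H)$ with $QH=H_*(M)\otimes\Lambda$, compatibly with continuation and change of coefficients. It identifies $U^a(0)$ with the part of $QH$ of level $<a$, and $V^a(0)$ with the quotient.
\item[(F3)] The number $c(\alpha,H)=\inf\{a:\alpha\text{ comes from }U^a(H)\}$ depends only on the homotopy class of the flow and the mean of $H$. Write $c(H)=c([M],H)$. Over $\K$ it is conjugation invariant, and $c(\alpha,\phi\psi)\le c(\alpha,\phi)+c(\psi)$.
\item[(F4)] The coefficients of differentials, continuation maps and homotopies count compactified spaces of Floer trajectories, and vanish when these are empty. Below the least area of a holomorphic sphere there are no bubbles or automorphisms, and regular spaces contribute their classical counts.
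\end{itemize}

For autonomous $F$ let $\zeta_\K(F)=\lim_{t\to\infty}c_\K(tF)/t$. Define the \emph{torsion depth}
\[\tau(H)=\inf\{d\ge0:\ V^a(H;R)\to V^{a+d}(H;R)\text{ kills all $R$-torsion, for every }a\}.\]

For $\phi\in\Ham_c(\R^{2n})$ let $v_\K(\phi)\ge0$ be Viterbo's invariant $c_+(\phi)$ over $\K$, recalled in Section \ref{s:gf}. We need its Floer-theoretic description \cite{MO,V96}.
\begin{itemize}
\item[(F5)] Let $w_0$ vanish on a ball containing $\supp H$ and increase, with small slope in $|z|^2$, outside this ball. Then the Floer homology of $H-w_0$ on $\R^{2n}$ is one-dimensional, and its generator has spectral invariant $v_\K(\phi_H)$.
\end{itemize}

\begin{thm}\label{props}
The invariants have the following properties. In items 3--5, $H_1,H_2\ge0$ are functions with disjoint supports.
\begin{enumerate}
\item[1.] (Hofer-Lipschitz) $|\tau(G)-\tau(H)|\le2\|G-H\|$. Adding a constant does not change $\tau$, and $\tau$ vanishes on loops. Hence $\tau(H)\le2\dH(\phi_H,\id)$.
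\item[2.] (Change of coefficients) $c_\ell\le c_R\le c_\Q+\tau$.
\item[3.] (Maximum) $c_\K(H_1+H_2)\le\max\{c_\K(H_1),c_\K(H_2)\}$.
\item[4.] (Valley) $c_R(H_1)\le c_\Q(H_1)+\tau(H_1+H_2)$.
\item[5.] (Ridge) $c_R(-H_1-H_2)\ge-\max\{c_\Q(H_1),c_\ell(H_2)\}$.
\item[6.] (Locality) Every point lies in a Darboux ball $B$ such that $c_\K(H)\le v_\K(\phi_H)$ for all $H$ supported in $[0,1]\times B$.
\end{enumerate}
\end{thm}

The main construction of the paper is the following.

\begin{thm}[Separation of characteristics]\label{sep}
\leavevmode
\begin{enumerate}
\item[(i)] If $\dim M\ge6$, there is a smooth $F:M\to[0,1]$ with $\zeta_\Q(F)<1/3$ and $\zeta_\ell(1-F)<1/3$.
\item[(ii)] If $\dim M\ge4$, there is a Hamiltonian map $\Theta$ with $c_\ell(\Theta)+c_\Q(\Theta^{-1})<0$.
\end{enumerate}
\end{thm}

When $\dim M\ge6$, part (ii) follows from (i) by taking $\Theta=\phi_F^{-t}$ with $t$ large.

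\section{Hofer's geometry: proofs}\label{s:hofer}

\subsection{Proof of Theorem \ref{flats}}
The sphere is treated in \cite{PS}. For other surfaces $\Ham$ is simply connected and non-contractible circles are heavy \cite{EP}. So the construction in Step 1 below works with the area coordinate of a non-contractible annulus. Assume now that $\dim M\ge6$, and take $F$ from Theorem \ref{sep}.

\medskip\noindent{\sc Step 1: The embedding.}
We have $\min F<1/3$ and $\max F>2/3$. Choose an interval of regular values in $(1/3,2/3)$, parametrize it by the volume of $\{F\le s\}$, and cut it into four equal parts. Given $h\in C_c^\infty(I)$, let $h^\#$ consist of copies of $h,-h,h,-h$ on these parts, in this order. Then $H=h^\#\circ F$ has zero mean, and $\Phi(h)=\phi_H$ is a homomorphism. Put $m=|h|_{C^0}$. Clearly $\dH(\Phi(h),\id)\le m$, and we must prove the reverse inequality.

\medskip\noindent{\sc Step 2: Vanishing.}
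We claim that for smooth $k\ge0$,
\begin{equation}\label{null}
\zeta_\Q(k\circ F)=0\ \text{ if }\supp k\subset[\tfrac13,1],\qquad
\zeta_\ell(k\circ F)=0\ \text{ if }\supp k\subset[0,\tfrac23]
\end{equation}
(compare \cite{MSV}). The two statements are symmetric, so we prove the first.

The functional $Z(k)=\zeta_\Q(k\circ F)$ is sublinear, monotone and the identity on constants. Let $k_j$ decrease to the indicator function of $[1/3,1]$, with $\supp k_j\subset(1/3-1/j,1]$, and put $\lambda=\lim Z(k_j)$. It suffices to show $\lambda=0$.

By Hahn--Banach there are probability measures $\mu_j\le Z$ on $[0,1]$ with $\mu_j(k_j)=Z(k_j)$. A weak limit $\mu\le Z$ satisfies $\mu(k_j)\ge\lambda$ for all $j$. If $0\le k\le1$ is supported in $[0,1/3)$, the maximum property gives, for large $j$,
\[\lambda+\lambda\mu(k)\le Z(k_j+\lambda k)\le\max\{Z(k_j),\lambda\}\longrightarrow\lambda.\]
So if $\lambda>0$, then $\mu$ is concentrated on $[1/3,1]$. This contradicts $\zeta_\Q(F)<1/3$.

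\medskip\noindent{\sc Step 3: Intermediate levels.}
Let $b$ be a $[0,1]$-valued function of $F$, supported in $\{1/3<F<2/3\}$ and equal to $1$ near a level $\{F=s\}$. Write $1-b=b_++b_-$, with $b_\pm$ supported in $\{\pm(F-s)>0\}$. By the ridge property and \eqref{null},
\begin{equation}\label{heavy}
c_R(tb)=t+c_R(-tb_+-tb_-)\ge t-o(t).
\end{equation}

\medskip\noindent{\sc Step 4: The lower bound.}
By construction there are $s_1<s_2$ in $(1/3,2/3)$ with $h^\#(s_1)=-m$ and $h^\#(s_2)=m$. Given $\delta>0$, choose a function $H'\ge0$ of $F$ that is $\delta$-close to $H+m$, vanishes near $\{F=s_1\}$, and equals $2m$ near $\{F=s_2\}$. Split it as $H_1+H_2$, with $H_1$ supported in $\{F>s_1\}$ and $H_2$ in $\{F<s_1\}$. Then $H_1\ge2mb$ for some $b$ as in Step 3. The valley property, \eqref{null} and \eqref{heavy} give
\[\tau(tH')\ge c_R(tH_1)-c_\Q(tH_1)\ge2mt-o(t).\]
For integers $t\to\infty$ we obtain
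\[2t\,\dH(\phi_H,\id)\ge2\dH(\phi_H^t,\id)\ge\tau(tH)\ge2(m-\delta)t-o(t).\]
Since $\delta$ is arbitrary, the proof is complete. \qed

\subsection{Proof of Theorem \ref{diam}}
Surfaces are covered by Theorem \ref{flats}. Otherwise take $\Theta$ from Theorem \ref{sep}, and put $2\delta=-c_\ell(\Theta)-c_\Q(\Theta^{-1})>0$. Every Hamiltonian $H$ with time-one map $\Theta^m$ represents $\gamma\Theta^m$ for some loop $\gamma$. Items 1 and 2 of Theorem \ref{props} give $c_\Q(\gamma)\ge c_\ell(\gamma)\ge-c_\ell(\gamma^{-1})$. Hence, with $\bar H$ generating the inverse flow,
\begin{align*}
2\|H\|\ge c_\Z(H)+c_\Z(\bar H)&\ge c_\Q(\gamma\Theta^m)+c_\ell(\Theta^{-m}\gamma^{-1})\\
&\ge c_\Q(\gamma)-m\,c_\Q(\Theta^{-1})+c_\ell(\gamma^{-1})-m\,c_\ell(\Theta)\ \ge\ 2\delta m.
\end{align*}
The spectral norm over $\Z$ is the infimum of $c_\Z(H)+c_\Z(\bar H)$, so both claims follow. \qed

\section{Floer theory at low energy}\label{s:floer}

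In this section we prove Theorem \ref{props}. We repeatedly use the following observation.

\begin{lma}\label{contract}
Let $k$ be an operator on a complete filtered complex that raises levels by at most $d$. Suppose that $\partial k+k\partial-1$ lowers levels by a fixed positive amount. Then every cycle of level $<a$ bounds a chain of level $<a+d$.
\end{lma}
\begin{proof}
The chain map $P=\partial k+k\partial$ has a filtered inverse, given by a geometric series. A cycle $z$ equals $\partial kP^{-1}z$.
\end{proof}

\subsection{A Mayer--Vietoris sequence}
The next lemma follows the argument of Varolgunes \cite{Var}.

\begin{lma}\label{MV}
Let $X_1,X_2\subset M$ be disjoint compact sets, and let $G_i\ge G_i'$ be Hamiltonians supported in $X_i$. For $W=U^a$ or $V^a$, the sequence of continuation maps
\[W(G_1+G_2)\to W(G_1'+G_2)\oplus W(G_1+G_2')\to W(G_1'+G_2'),\]
in which the second arrow is the difference, is exact. If $G_1'=G_2'=0$ and $W=V^a$, the first arrow is injective. If $G_1=G_2=0$ and $W=U^a$, the second is surjective.
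\end{lma}
\begin{proof}
Take neighborhoods $O_i\supset X_i$ with disjoint closures. Take a $C^2$-small Morse function $f$ with no critical points on $\partial O_i$, whose flow cannot join $\bar O_1$ to $\bar O_2$ in unit time. Approximate $G_i,G_i'$ by generic $K_i,K_i'$ which vanish outside $O_i$ and satisfy $K_i>K_i'$ on $O_i$. The four Hamiltonians $f+K_1+K_2,\dots,f+K_1'+K_2'$ are then non-degenerate. After adding small constants, such choices are cofinal.

Form the total complex of the square of monotone continuation maps and its homotopy. A trajectory that does not lower the action is stationary, and sits on an orbit along which the Hamiltonian does not change. Such continuation trajectories are regular. By compactness, all other contributions lower the action by a fixed positive amount.

Each orbit meets exactly one $O_i$, or else is a critical point of $f$ outside both. An orbit of the first kind contributes the cone of an identity map to the action-preserving part of the total complex. An orbit of the second kind contributes a square of identity maps. So Lemma \ref{contract} applies with $d=0$, and all sublevel and quotient complexes of the total complex are acyclic. This yields long exact sequences, and exactness in the middle passes to the limit.

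On total homology all four maps are isomorphisms, so the connecting map vanishes there. By (F2), $HF\to V^a(0)$ is onto and $U^a(0)\to HF$ is injective. For the approximations of $0$ the same holds up to action shifts tending to zero. This gives the last two claims.
\end{proof}

\subsection{Items 1--5}
The Lipschitz bound follows from (F1), and a constant only shifts the filtration.

Let $G$ generate a loop, and compose it with a small Morse function $f$. By compactness, as $f\to0$ each trajectory has energy either $o(1)$ or at least a fixed $\hbar>0$. Undoing the loop as in \cite{Sei} shows that trajectories of the first kind compute $H_*(M;R)\otimes\Lambda$, which is free. Cancel the contractible summand by homological perturbation. Up to action errors $o(1)$, we get a free complex of the same rank as $QH$. By (F2) its differential is zero, so $\tau(G)=0$. Finally, if $\phi_H=\phi_K$, then the Hamiltonian of the loop $\phi_H^t(\phi_K^t)^{-1}$ is $\|K\|$-close to $H$. This proves item 1.

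Reduction modulo $\ell$ gives $c_\ell\le c_R$. Chains in the quotient complexes are finite sums, so $V^a(H;\Q)=V^a(H;R)\otimes\Q$. Thus for $a>c_\Q(H)$ the image of $[M]$ in $V^a(H;R)$ is torsion. This proves item 2.

Item 3 follows from the injectivity in Lemma \ref{MV}.

For item 4 let $a>c_\Q(H_1)\ge0$, and let $x\in V^a(H_1;R)$ be the image of $[M]$. It is torsion and maps to zero in $V^a(0)$. By Lemma \ref{MV}, the pair $(x,0)$ lifts to a torsion element of $V^a(H_1+H_2;R)$. Hence $x$ dies in $V^{a+d}$ for every $d>\tau(H_1+H_2)$.

For item 5 let $a>c_R(-H_1-H_2)$. By Lemma \ref{MV}, $[M]=\alpha_1+\alpha_2$ with $c_R(\alpha_i,-H_i)\le a$. By (F3), $c_\K(\alpha_i,0)\le a+c_\K(H_i)$. Suppose $a<-\max\{c_\Q(H_1),c_\ell(H_2)\}$. Then the level-zero coefficient of $[M]$ vanishes in $\alpha_1$ and is divisible by $\ell$ in $\alpha_2$. This is impossible, since these coefficients add up to $1$.

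\subsection{Locality}
Related statements appear in \cite{GG,GT}. Fix concentric Darboux balls $B_1\Subset B_2\Subset B_3$, and $w_0$ as in (F5) with zero set $\bar B_1$. Fix a $C^2$-small $f\le0$ on $M$ which equals $-w_0$ on $B_3$ and is Morse outside $\bar B_1$.

The flow of $f$ preserves the shell $\bar B_3\setminus B_2$ and has no one-periodic orbits there. By the crossing energy lemma \cite{U09,He}, there is $\hbar>0$ such that every trajectory meeting both boundary spheres has energy at least $\hbar$, for all Floer data that are fixed on the shell. We also take $\hbar$ below the areas of holomorphic spheres, and below the energies of non-constant trajectories of $f$ outside $B_2$.

Let $B\Subset B_1$ be a concentric ball whose displacement energy $e$ in $B_1$ is much smaller than $\hbar$. Given $H$ supported in $B$, choose a radial non-decreasing $H'\le\min(H,0)$ supported in $B$. Consider the cone $C$ of $CF(f+H)\to CF(f+H')$, and the chain map
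\[\iota:CF(f)\to CF(f+H')\to C.\]
Here we perturb inside $B_2$ for non-degeneracy, keeping the inequalities and leaving $f$ with a single critical point in $B_2$. We suppress the resulting arbitrarily small action errors.

Let $(C_0,\iota_0)$ be the same objects on $\R^{2n}$, with $-w_0$ in place of $f$. By (F4) and the choice of $\hbar$, modulo terms that lower the action by at least $\hbar$, the pair $(C,\iota)$ is a direct sum. One summand is $(C_0,\iota_0)\otimes\Lambda$. The other is the cone of the identity on the outer critical points of $f$, with the inclusion of its target.

By the usual displacement argument, the barcodes of $H-w_0$ and $H'-w_0$ are $O(e)$-close to that of $-w_0$. So $C_0$ has a contraction raising levels by $d=O(e)<\hbar$, and Lemma \ref{contract} applies to $C$. Moreover, all orbits of $H'-w_0$ have non-positive action. Hence, by (F5), the image under $\iota_0$ of the generator of $CF(-w_0)$ bounds in $C_0$ at level $v=v_\K(\phi_H)$.

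It follows that there is an operator $k:CF(f)\to C$, raising levels by at most $v$, such that $\iota-\partial k$ raises levels by at most $v-\hbar$. Let $z$ be a cycle of level $<\delta$, where $\delta>0$. By Lemma \ref{contract}, the cycle $\iota z-\partial kz$ bounds below level $a=v+\delta$. So does $\iota z$.

Take for $z$ the image of $[M]\in U^\delta(0)$. We conclude that the image of this class in $U^a(f+H')$ comes from $U^a(f+H)$. It also comes from its image in $U^a(H')$. By Lemma \ref{MV}, applied to $H\ge H'$ and $0\ge f$, these two classes lift to a class in $U^a(H)$. This class represents $[M]$, so $c_\K(H)\le v+\delta$. \qed

\section{Generating functions and grids}\label{s:gf}

\subsection{Tame functions}
Call a smooth family $F_\sigma:\R^N\to\R$, $\sigma\in[0,1]$, \emph{tame} if $|\nabla F_\sigma(x)|\ge C^{-1}|x|-C$ and $|\partial_\sigma F_\sigma(x)|\le C(1+|x|^2)$ for some $C$.

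\begin{lma}\label{stab}
If $F_\sigma$ is tame and $|\partial_\sigma F_\sigma|<\delta$ at all critical points, then $|F_1\circ\Psi-F_0|\le\delta$ for some diffeomorphism $\Psi$.
\end{lma}
\begin{proof}
Integrate $-(\partial_\sigma F)\nabla F/|\nabla F|^2$, cut off near the critical points. This vector field has linear growth, so it is complete.
\end{proof}

Suppose that $F$ is tame and $H_*(\R^N,\{F<-b\};\K)$ is one-dimensional for $b\gg0$. The \emph{essential value} $e_\K(F)$ is the infimum of those $a$ for which $\{F<a\}$ carries the generator. Put
\[\mathcal H_a(F)=H^*(\{F>a\},\{F>b\};\K),\qquad b\gg0.\]
By duality, $e_\K(F)$ is also the supremum of those $a$ for which the generator of $\mathcal H_{-\infty}(F)$ survives in $\mathcal H_a(F)$.

\subsection{Viterbo's invariants}
On $\R^{2n}$, Hamilton's equations read $\dot q=-\partial_pH$, $\dot p=\partial_qH$. Put $L=\{p=0\}$ and $L'=\{q=0\}$. For a closed set $Y$, let $\cG(Y)$ be the group of maps generated by Hamiltonians with compact support \emph{disjoint} from $Y$.

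We recall standard facts from \cite{V92,Th}. Every $\theta\in\Ham_c(\R^{2n})$ has a generating function $S(Q,p,\varsigma)$, equal to a non-degenerate quadratic form in $\varsigma$ plus a $C^1$-bounded function. This means that $\theta(q,p)=(Q,P)$ if and only if, for some $\varsigma$,
\[\partial_\varsigma S=0,\qquad q=Q+\partial_pS,\qquad P=p+\partial_QS.\]
An isotopy has a family $S_t$, starting from the quadratic form, with $\partial_tS_t=H_t(Q,P)$ at fiberwise critical points. The product $\theta_2\theta_1$ is generated by
\begin{equation}\label{comp}
S_2(Q,p+x',\varsigma_2)+S_1(Q-x,p,\varsigma_1)+x\cdot x'.
\end{equation}
A compactly supported function of $(Q,p)$ with small mixed second derivatives is itself a generating function.

Let $w(Q,p)$ be radial, zero on a large ball, increasing outside it, and quadratic at infinity. For $X=\R^{2n}$, $L$ or $0$, the number
\[v_\K(\theta;X)=e_\K\big((S-w)|_{(Q,p)\in X}\big)\]
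depends only on $\theta$. It is monotone and $1$-Lipschitz in the Hamiltonian. Viterbo's invariant is $v_\K(\theta)=v_\K(\theta;\R^{2n})$. It is subadditive, and bounded by the displacement energy of the support. It is invariant under symplectic conjugation and scales with the symplectic form. Also $v_\K(\theta^{-1})=e_\K(-S-w)$. Subadditivity and conjugation invariance give
\begin{equation}\label{shuffle}
v_\K(\sigma_1\gamma_1\cdots\sigma_m\gamma_m)\le\sum_i v_\K(\sigma_i)+v_\K(\gamma_1\cdots\gamma_m).
\end{equation}
The same inequality holds for $c_\K$ on $M$.

For Hamiltonians supported in disjoint closed coordinate boxes we have the max formula of \cite{HLS}:
\begin{equation}\label{max}
v_\K(\theta_1\cdots\theta_r)=\max_j v_\K(\theta_j).
\end{equation}
It holds over every field. Indeed, outside the boxes the only fiberwise critical value of $S$ is $0$, so for $a>0$ the group $\mathcal H_a(S-w)$ splits over the boxes. By the fiberwise version of Lemma \ref{stab}, the $j$-th summand does not change when the other factors are deformed to the identity.

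\begin{lma}\label{push}
Let $\theta\in\Ham_c(\R^{2n})$ and $\eps>0$.
\begin{enumerate}
\item[(i)] There is $\psi\in\cG(L)$ with $v_\K(\theta\psi)\le\max\{0,v_\K(\theta;L)\}+\eps$.
\item[(ii)] If $v_\K(\theta;0)=0$, there are $\psi\in\cG(L)$ and $\psi'\in\cG(L')$ with $v_\K(\psi'\theta\psi)\le\eps$. For another such pair, $v_\K((\psi'\theta\psi)^{-1})\le\eps$.
\end{enumerate}
\end{lma}
\begin{proof}
Let $X=L$ in (i) and $X=0$ in (ii). Take $0\le k\in C_c^\infty(\R^n\setminus0)$ and a cutoff $\beta$ equal to $1$ on the unit ball. For $r\gg0$, the function $-k(p)\beta(Q/r)$ generates some $\psi\in\cG(L)$. Then $S-k(p)\beta(Q/r)$ generates $\theta\psi$, because $\psi$ is a shear over $|Q|<r$ and $\theta$ is the identity for large $|Q|$. In case (ii), subtract also $k(Q)\beta(p/r')$ with $r'\gg r$. This multiplies on the left by some $\psi'\in\cG(L')$. Call the resulting function $S'$, and put $F=S'-w$.

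The fiberwise critical values of $S$ vanish outside a compact set. So for any $\delta>0$ we can choose $k$ such that those of $F$ are non-positive outside the $\delta/2$-neighborhood of $X$. For $a>0$, the fiberwise gradient flow and Mayer--Vietoris show that $\mathcal H_a(F)$ is unchanged by restriction to the $\delta$-neighborhood of $X$. Over this neighborhood $F\le(S-w)\circ\mathrm{pr}_X+\eps$, if $\delta$ is small. The generator is the fiberwise Thom class, so it vanishes in $\mathcal H_a(F)$ once $a>\max\{0,v_\K(\theta;X)\}+\eps$. For the last claim, apply the same argument to $-S$.
\end{proof}

\subsection{Two Lagrangian grids}
Let $\Gamma=(\R\times\Z)\cup(\Z\times\R)\subset\R^2$, and put
\[\cL=\Gamma^n,\qquad \cL'=\cL+(\tfrac12,\dots,\tfrac12).\]
The balls of radius $1/5$ about the points of $\cL\cap\cL'$ lie in disjoint coordinate boxes. We call them \emph{crossing balls}. In each of them we use coordinates, obtained by a translation and quarter turns of the factors, in which $\cL=L$ and $\cL'=L'$. All choices are $\Z^{2n}$-periodic.

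\begin{lma}\label{grid}
We have $v_\K\le n$ on $\cG(\cL)$ and on $\cG(\cL')$.
\end{lma}
\begin{proof}
A Hamiltonian supported off $\cL$ is at most $\sum_iH_i$, where $H_i=k(z_i)\prod_{j\ne i}\beta(z_j)$. Here $0\le k\in C_c^\infty(\R^2\setminus\Gamma)$, and $\beta$ is a cutoff equal to $1$ on a large disc containing $\supp k$. The $H_i$ commute. The support of $k$ lies in finitely many disjoint discs of area less than $1$. So $\supp H_i$ has displacement energy at most $1$.
\end{proof}

\subsection{Two planar graphs}\label{graphs}
The prime $\ell$ enters through the following planar graph. Its vertices are $o_0,\dots,o_{\ell+1}$ and $o=o_{\ell+2}$. For $0\le i\le\ell+1$ it has a spoke $s_i$ from $o$ to $o_i$, and a rim edge $r_i$ from $o_i$ to $o_{i+1}$. Let $\mathcal Z$ be its space of $1$-cycles over $\K$. A cycle has arbitrary coefficients $x_i$ on the spokes, and coefficient $x_0+\dots+x_i$ on $r_i$.

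Put $r=r_{\ell+1}$ and $\Delta=\{(0,0)\}\cup\{(i,\ell+2-i):1\le i\le\ell+1\}$. Consider the set of pairs of edges
\[\mathcal P=\{(s_i,s_j):(i,j)\notin\Delta\}\cup\{(r_i,r_{\ell+2-i}):1\le i\le\ell+1\}.\]
It has $(\ell+2)^2-1$ elements. A tensor $z=(z_{ij})\in\mathcal Z\otimes\mathcal Z$ has zero coefficient on all pairs in $\mathcal P$ exactly when it is supported on $\Delta$ and $z_{i,\ell+2-i}=-z_{00}$ for all $i$. Therefore:
\begin{equation}\label{det}
\text{such tensors form a line, on which the coefficient of $(r,r)$ equals }-\ell z_{00}.
\end{equation}

We will place two piecewise linear copies $A,B$ of the graph in a surface. Given a set of pairs of edges $(e,e')$, we can arrange that for each pair there is a marked point interior to both $e\subset A$ and $e'\subset B$, with all marked points distinct. To do so, choose the points on each copy and move $B$ by a compactly supported piecewise linear homeomorphism. We write $\Pi$ for the set of marked points. Other intersections of $A$ and $B$ are allowed.

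\section{Separation in dimension four}\label{s:four}

In this section $n=2$.

\begin{lma}\label{stalk}
There is $\theta\in\Ham_c(\R^4)$ with $v_\ell(\theta;0)<v_\Q(\theta;0)$.
\end{lma}
\begin{proof}
Place $A,B$ in $\R^2\cup\{\infty\}$ with the edges $r$ through $\infty$, and with marked points for $\mathcal P$. Remove $\infty$. We may assume that outside a compact set $A$ is the first coordinate axis and $B$ is the second. Choose smooth $d_A,d_B,d_\Pi\ge0$ with zero sets $A,B,\Pi$, equal near infinity to $x_2^2$, $x_1^2$, $1$ respectively. On $\R^2\times\R^2$ put
\[\rho=|x-x'|^2+d_\Pi(x),\qquad F_\lambda=\rho-\lambda d_A(x)-\lambda d_B(x')=f(x)+h(x')-2x\cdot x'.\]
Up to $C^1$-bounded terms, $f$ and $h$ are the forms $f_0=x_1^2-(\lambda-1)x_2^2$ and $h_0=x_2'^2-(\lambda-1)x_1'^2$. For $\lambda>1$ the quadratic part of $F_\lambda$ is non-degenerate, with maximal negative plane $N=\{x_1=x_2'=0\}$. Fix a circle $\gamma\subset N$ so large that, for all large $\lambda$, $F_\lambda<0$ on $\gamma$ and on the part of $N$ outside it.

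The locally finite $2$-cycles of $A\times B$ form the space $\mathcal Z\otimes\mathcal Z$. The linking number of such a cycle with $\gamma$ is, up to sign, its coefficient on $(r,r)$. On $A\times B$ the function $\rho$ is proper and vanishes only at the points $(\pi,\pi)$, $\pi\in\Pi$.

Over $\Q$, \eqref{det} gives a cycle which avoids these points and links $\gamma$ non-trivially. On its support $F_\lambda=\rho\ge\delta$, for some $\delta>0$ independent of $\lambda$. Every representative of the generator meets this support, so $e_\Q(F_\lambda)\ge\delta$.

Let $Y$ be $A\times B$ minus small open discs about the points $(\pi,\pi)$, on which $\rho<\delta/2$. Over $\F_\ell$, \eqref{det} shows that $\gamma$ links every cycle of $Y$ trivially. By Alexander duality, $\gamma$ bounds a compact $\F_\ell$-chain in $\R^4\setminus Y$. The closed sets $\{F_\lambda\ge\delta/2\}$ decrease to a subset of $Y$, so they miss this chain for large $\lambda$. Fix such a $\lambda$. Then $e_\ell(F_\lambda)\le\delta/2$.

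The forms $sf_0+th_0-2x\cdot x'$ are non-degenerate for all $s,t\in[0,1]$. Multiply $f$ and $h$ by a cutoff $\beta$ equal to $1$ on a large disc, with $|x||\nabla\beta|$ small. The linear homotopy is then tame and creates no critical points, so the essential values do not change. Thus we may assume that $f,h$ have compact support.

For large $\varrho$, let $\theta$ be the product of the maps generated by $S_1=f(Q)\beta(p/\varrho)$ and $S_2=h(p/2)\beta(Q/\varrho)$. By \eqref{comp}, its generating function over $0$ is $f(-x)+h(x'/2)+x\cdot x'$. This is our function after a linear change of variables.
\end{proof}

\subsection*{Proof of Theorem \ref{sep}(ii) in dimension four}
Fix a partition of unity $\beta_1,\dots,\beta_N$ subordinate to balls with the locality property. Put $\eps=1/(10N)$.

\medskip\noindent{\sc Step 1: One crossing.}
Let $b$ be a compactly supported radial function, constant on a ball containing $\supp\theta$. Suppose it varies so slowly that $\phi_b^t(L)\cap L'=0$ for $|t|\le1$. By Lemma \ref{stab}, composing $\theta$ with $\phi_b$ adds $b(0)$ to $v_\K(\theta;0)$. So we may assume $v_\ell(\theta;0)=0$ and $v_\Q(\theta;0)=a>0$.

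By Lemma \ref{push}, choose $\psi_1\in\cG(L)$ and $\psi_1'\in\cG(L')$ such that $\sigma_1=\psi_1'\theta\psi_1$ has $v_\ell(\sigma_1)\le\eps a$. Next take $0\le b\le a$ as above, equal to $a$ on a ball containing the supports of $\theta$ and $\psi_1'$. Since $v_\Q(\phi_b^{-1}\theta;0)=0$, there are $\psi_2\in\cG(L)$ and $\psi_2'\in\cG(L')$ such that $\sigma_2=\psi_2'\phi_b^{-1}\theta\psi_2$ has $v_\Q(\sigma_2^{-1})\le\eps a$. The map $\theta_0=\psi_1'\theta\psi_2$ then satisfies
\begin{equation}\label{cross}
\theta_0\in\sigma_1\,\cG(L),\qquad \phi_b^{-1}\theta_0\in\cG(L')\,\sigma_2 .
\end{equation}
After a homothety, which rescales $a$, all these Hamiltonians are supported in the ball of radius $1/5$.

\medskip\noindent{\sc Step 2: All crossings.}
Let $\beta=\beta_i$, viewed on $\R^4$, and $\beta^k(z)=\beta(z/k)$. Put a copy of the model in each crossing ball that meets $\supp\beta^k$. Let $\hat b$ be the sum of the copies of $b$, and $\hat\theta$ the product of the copies of $\theta_0$. Let $\nu$ be a periodic cutoff, equal to $1$ near $\cL'$ and supported in a thin neighborhood of it. Define
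\[E=\hat b+(a-\hat b)\nu\beta^k\ \ge\ a\nu\beta^k,\qquad T=\phi_E\,\phi_{\hat b}^{-1}\,\hat\theta.\]

If the neighborhood is thin enough, independently of $k$, then $E=\hat b$ near $\phi_{\hat b}^t(\cL)$ for $|t|\le1$. Hence $\phi_E\phi_{\hat b}^{-1}\in\cG(\cL)$. Fix an integer $m\ge2/(\eps a)$. By \eqref{cross}, \eqref{shuffle}, \eqref{max} and Lemma \ref{grid},
\[v_\ell(T^m)\le m\eps a+2\le2m\eps a.\]

We can also write $T=\phi_E\psi'\hat\sigma_2$, where $\hat\sigma_2$ is the product of the copies of $\sigma_2$. The Hamiltonian of $\psi'$ vanishes on a uniform neighborhood of $\cL'$. For large $k$, the flow of $a\beta^k$ moves points by an arbitrarily small distance in time $m$. It follows that $(\phi_{a\nu\beta^k}\psi')^{-m}\phi^m_{a\beta^k}\in\cG(\cL')$. By monotonicity and the same three estimates,
\[v_\Q(T^{-m}\phi^m_{a\beta^k})\le m\eps a+2\le2m\eps a.\]

\medskip\noindent{\sc Step 3: Patching.}
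Shrink $\R^4$ by the factor $k$, and put $t=ma/k^2$. For large $k$, the map $T^m$ becomes a map $\Theta_i$ supported in the $i$-th ball. By locality,
\[c_\ell(\Theta_i)\le2\eps t,\qquad c_\Q(\Theta_i^{-1}\phi^t_{\beta_i})\le2\eps t.\]
Since $\sum\beta_i=1$ and $t\to0$, the product $\prod_i\phi^t_{\beta_i}$ is generated by a Hamiltonian $\ge t/2$ when $k$ is large. By \eqref{shuffle}, the map $\Theta=\prod_i\Theta_i$ satisfies
\[c_\ell(\Theta)+c_\Q(\Theta^{-1})\le4N\eps t-t/2<0.\qquad\qed\]

\section{Separation in higher dimensions}\label{s:six}

In this section $n\ge3$.

\subsection{A critical point with torsion}

\begin{lma}\label{cone}
There are functions $f,h$ on $\R^n$, positively homogeneous of degree two and smooth off $0$, with the following properties. The function $g(q,\xi)=f(q)+h(\xi)+q\cdot\xi$ has no critical point other than $0$. The sets $\{g<0\}$ and $\{g>0\}$ are $\Q$-acyclic, but not $\F_\ell$-acyclic.
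\end{lma}
\begin{proof}
Place $A,B$ semialgebraically in $S^2\subset S^{n-1}$, with marked points for $\mathcal P\cup\{(r,r)\}$. Choose semialgebraic $C^1$ functions $d_A,d_B,d_\Pi\ge0$ on $S^{n-1}$ with zero sets $A,B,\Pi$, and extend them homogeneously of degree two. Put $\rho=|q-\xi|^2+d_\Pi(q)$ and
\[2g=\lambda\big(d_A(q)+d_B(\xi)\big)-\rho+\delta\big(|q|^2+|\xi|^2\big).\]

On $S^{2n-1}$, the coefficient of $\lambda$ vanishes exactly on the join $J=A*B$. The reduced homology of $J$ is $\mathcal Z\otimes\mathcal Z$, in degree $3$. On $J$ the function $\rho$ vanishes only at the points $(\pi,\pi)/\sqrt2$, $\pi\in\Pi$. These are interior to the cells $e*e'$ of the marked pairs. So the reduced homology of $J\setminus\{\rho=0\}$ is the homology of the two-term complex $\mathcal Z\otimes\mathcal Z\to\K^\Pi$. Its terms have equal dimension. By \eqref{det}, it is acyclic over $\Q$ and not over $\F_\ell$.

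We now apply semialgebraic triviality \cite{BCR} twice. For small $\delta$, the set $J\cap\{\rho\ge\delta\}$ has the same homology as $J\setminus\{\rho=0\}$. The compact sets $\{g\le0\}\cap S^{2n-1}$ decrease to it as $\lambda\to\infty$, and have the same homology for large $\lambda$.

By Sard's theorem for semialgebraic functions, $0$ is a regular value of $g|_{S^{2n-1}}$ for $(\lambda,\delta)$ outside a semialgebraic curve. Choose such parameters, and approximate $d_A,d_B,d_\Pi$ in $C^1(S^{n-1})$ by smooth functions. Alexander duality gives the claim for $\{g>0\}$.
\end{proof}

For small $\eta>0$, cut off $f$ and $h$ at scale $\eta$ so that they vanish near $0$. We keep the notation $f,h,g$. The Hessians are bounded uniformly in $\eta$, and $|\nabla g(x)|\ge C^{-1}|x|-C\eta$. The formulas
\[\xi=p-\nabla f(q),\qquad y=q+\nabla h(\xi)\]
define global symplectic coordinates $(y,\xi)$, Lipschitz uniformly in $\eta$, and $\nabla g(q,\xi)=(p,y)$. Let $D$ be the Lagrangian plane $\{y=0\}$. Note that $D\cap\{|p|\le1\}$ is compact.

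The next two lemmas say that $D$ almost misses $L$ over $\Q$, while it crosses $L$ essentially over $\F_\ell$.

\begin{lma}\label{Qside}
If $H$ has compact support in $\{|y|\le\eta\}$, then $v_\Q(\phi_H;L)\le C\eta^2$, where $C$ is independent of $H$ and $\eta$.
\end{lma}
\begin{proof}
By monotonicity we may replace $H$ by $\kappa(y)$ times a cutoff. Here $\kappa\ge0$ is supported in $\{|y|<2\eta\}$, and the cutoff equals $1$ near the compact trace of $L\cap\supp\kappa$ under the flow of $\kappa$ up to time one. Put $g_y=g-\xi\cdot y$. Differentiating shows that $\phi_H^s(L)$ is generated, over the base variable $q$, by
\[\Sigma_s(q;\xi,y,q',\xi')=g_y(q,\xi)-g_y(q',\xi')+s\kappa(y).\]
Put $F_s=\Sigma_s-w(q,0)$.

We first check that $v_\Q(\phi_H;L)=e_\Q(F_1)$. Let $S_t$ generate $\phi_H^t$, and consider the family
\[S_{1-s}(Q,p,\varsigma)+p\cdot(Q-q)+\Sigma_s-w(Q,0).\]
It is tame. Indeed, since $\nabla f$ and $\nabla h$ are Lipschitz, a bound on the gradient linearly bounds $\varsigma$, $Q-q$, $q-q'$, $\xi-\xi'$, $\partial_q\Sigma_s$ and $p$. It then bounds $\nabla w$, and so all the variables. The $s$-derivative vanishes at critical points, because $H$ is conserved.

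At $s=1$, deform the argument of $w$ from $Q$ to $q$. This gives $F_1$ plus a quadratic form in extra variables. At $s=0$, scale $f$ and $h$ to zero, and then scale the argument $p$ of $S_1$ to zero. After a linear change of variables, this gives $(S_1-w)|_L$ plus a quadratic form in extra variables. These deformations are also tame, with zero derivative at critical points. So Lemma \ref{stab} gives the equality. In particular $e_\Q(F_0)=0$.

For $|y|<3\eta$, the critical points of $g_y$ have norm $O(\eta)$. So its critical values lie in $(-d,d)$, with $d=C\eta^2$. By Lemmas \ref{stab} and \ref{cone}, the set $\{-g_y<t\}$ is $\Q$-acyclic whenever $|t|\ge d$. Let $\vartheta$ be the continuous function that vanishes on $[-d,d]$ and has slope one elsewhere. Then all sublevel sets of $\vartheta(-g_y)$ are $\Q$-acyclic.

Over $|y|<3\eta$, define $F_s'$ by replacing the term $-g_y(q',\xi')$ in $F_s$ by $\vartheta(-g_y(q',\xi'))$. On the open set $\{F_s'<a\}$, forgetting $(q',\xi')$ is a surjective submersion with $\Q$-acyclic fibers. Hence it is a rational homology equivalence, and
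\[H_*(\{F_0'<a\},\{F_1'<a\};\Q)=0\quad\text{for all }a.\]
Now $|F_s'-F_s|\le d$, and $F_0=F_1$ off $\supp\kappa$. By excision, every class in $H_*(\{F_0<a\},\{F_1<a\};\Q)$ dies at level $a+2d$. For $a>0$ the set $\{F_0<a\}$ carries the generator, so $\{F_1<a+2d\}$ does too.
\end{proof}

\begin{lma}\label{lside}
Fix $\eta$ and $d>0$. There is a constant $C(\eta,d)$ such that $v_\ell(\phi_H)\le C(\eta,d)$ whenever $H$ has compact support in
\[\{|p|\le1\}\setminus\bigcup_{q_0\in d\Z^n}\big(D+(q_0,0)\big).\]
\end{lma}
\begin{proof}
We work over $\F_\ell$, and all constants are independent of $H$. Let $S_t$ generate $\phi_H^t$. Call a function $F$ \emph{$C$-small} if $\mathcal H_a(F)\to\mathcal H_{a+C}(F)$ vanishes for all $a>C$.

We first show that every fiber $S_1(Q,p,\cdot)$ is $C$-small. If $|p|>1$, its only critical value is $0$. Let $|p|\le1$, let $q_0\in d\Z^n$ be nearest to $Q$, and put $G(q,\xi)=q\cdot p-g(q,\xi)$.

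Consider the tame family $S_t(q_0+q,p,\varsigma)+G(q,\xi)$. Its critical points correspond to points of $D+(q_0,0)$. There $H_t=0$, so the $t$-derivative vanishes. Next consider the tame family
\[S_1\big(\sigma(q_0+q)+(1-\sigma)Q,\,p,\,\varsigma\big)+G(q,\xi).\]
At a critical point $\nabla g=((1-\sigma)p+\sigma P,0)$, where $|P|\le1$ because the flow preserves $\{|p|\le1\}$. So $q$ is bounded, and so is the $\sigma$-derivative $(q_0+q-Q)\cdot(P-p)$.

By Lemma \ref{stab}, the direct sum $S_1(Q,p,\cdot)\oplus G$ is, up to a diffeomorphism, at bounded distance from a stabilization of $G$. The critical values of $G$ are bounded, so this direct sum is $C$-small. By Lemma \ref{cone}, the barcode of $G$ has an infinite bar. By the K\"unneth formula, a bounded shift of the module $\mathcal H_\bullet(S_1(Q,p,\cdot))$ is a summand of the module of the direct sum. This proves the claim on fibers.

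We pass from fibers to the total space as in the inverse reduction inequality \cite{Vi}. The function $S_1$ is Lipschitz in $(Q,p)$. So by the K\"unneth formula it is $(C+1)$-small over any open set of sufficiently small diameter, and over any disjoint union of such sets. Cover $\R^{2n}$ by $2n+1$ such unions. By Mayer--Vietoris, if $S_1$ is $C'$-small over $O$, $O'$ and $O\cap O'$, then it is $2C'$-small over $O\cup O'$. By induction $S_1$ is $4^n(C+1)$-small. Since $S_1-w\le S_1$, this bounds $v_\ell(\phi_H)$.
\end{proof}

\subsection{A periodic function}

\begin{prop}\label{periodic}
For every $\eps>0$ there is a smooth periodic $\chi:\R^{2n}\to[0,1]$ such that, for all $t\ge0$ and all compactly supported $\beta$ with $0\le\beta\le1$,
\[v_\Q(\phi^t_{\beta\chi})\le\eps t+n+1,\qquad v_\ell(\phi^t_{\beta(1-\chi)})\le\eps t+n+1.\]
\end{prop}
\begin{proof}
{\sc Step 1: Construction.}
Fix a smooth $G_0(p)\in[0,1]$, equal to $0$ for $|p|\le1/2$ and to $1$ for $|p|\ge3/4$. Let $u$ be a cutoff with compact support in $\{|y|<\eta/2\}$, equal to $1$ near $D\cap\{|p|\le1\}$.

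Since $y$ is uniformly Lipschitz, there is a time $s=\eta/C$ such that the functions $u\circ\phi^t_{G_0}$, $0\le t\le s$, are bounded above by one function $H$ with compact support in $\{|y|<\eta\}$. Lemmas \ref{Qside} and \ref{push} give $\psi\in\cG(L)$ with $v_\Q(\phi_H^s\psi)\le C\eta^2$. Fix $\eta$ so small that $s\le1$ and
\begin{equation}\label{rate}
v_\Q(\phi_H^s\psi)\le\eps s.
\end{equation}

Choose $d\ge3$ such that $H$ and the Hamiltonian of $\psi$ are supported in the ball of radius $d/3$. Put $\mu=1/(100d)$, and let $\alpha\le\mu$ be a small parameter. Rescale the model by $(q,p)\mapsto(\alpha q,\mu p)$. This multiplies times and actions by $\alpha\mu$. In each crossing ball, place the translates of the rescaled model by all $q_0\in\alpha d\Z^n$ with $|q_0|\le1/10$. These copies $u_j,H_j,\psi_j$ lie in disjoint boxes, and $\psi_j\in\cG(\cL)$.

Choose a periodic $G$ with values in $[0,1]$ which vanishes near $\cL$, equals $1$ outside the $\mu$-neighborhood of $\cL$, and equals $G_0(p/\mu)$ on the crossing balls. Define $\chi$ by
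\[1-\chi=(1-G)\Big(1-\sum_ju_j\Big).\]

\medskip\noindent{\sc Step 2: The rational estimate.}
We have $\beta\chi\le\beta'G+\sum u_j$, where the sum is finite and the cutoff $\beta'$ equals $1$ on a large ball. Put $s'=\alpha\mu s$. The time-$s'$ map of the right-hand side is $\phi^{s'}_{\beta'G}\prod\theta_j$, where $\theta_j$ is generated by $u_j\circ\phi^t_{\beta'G}\le H_j$. Write this map as
\[\phi^{s'}_{\beta'G}\cdot\prod_j(\theta_j\psi_j)\cdot\prod_j\psi_j^{-1}.\]
The outer factors lie in $\cG(\cL)$. By \eqref{max} and \eqref{rate}, the middle factor has $v_\Q\le\eps s'$. By \eqref{shuffle} and Lemma \ref{grid}, the $m$-th power has $v_\Q\le m\eps s'+n$. This gives the first estimate, for every $\alpha$.

\medskip\noindent{\sc Step 3: The estimate modulo $\ell$.}
Let $b(q)$ be a cutoff equal to $1$ for $|q|\le1/50$ and to $0$ for $|q|\ge1/25$. Let $K_i$ be the function $(1-\chi)b$ on the $i$-th crossing ball, extended by zero. Then $K=1-\chi-\sum K_i\ge0$ vanishes near $\cL'$. As before, $\beta(1-\chi)\le\beta'K+\sum K_i$ with a finite sum.

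The flow of $\beta'K$ preserves $\supp(1-\chi)$. On the crossing balls involved, its speed in the $q$-direction is $|\partial_pK|$, which is bounded \emph{independently of $\alpha$}. So there is $0<s''\le1$, independent of $\alpha$, such that for $0\le t\le s''$ the function $K_i\circ\phi^t_{\beta'K}$ is supported in
\[\supp(1-\chi)\cap\{|q|\le1/20,\ |p|\le\mu\}.\]
This set misses all translates of the rescaled $D$ by $\alpha d\Z^n$. By Lemma \ref{lside} and \eqref{max}, the time-$s''$ map of $\beta'K+\sum K_i$ is the product of $\phi^{s''}_{\beta'K}\in\cG(\cL')$ and a map with $v_\ell\le\alpha\mu\,C(\eta,d)$. Choose $\alpha$ so that this is at most $\eps s''$, and conclude as in Step 2.
\end{proof}

\subsection{Proof of Theorem \ref{sep}(i)}
We patch by cutting time into short steps, as in \cite{EPZ}. Fix a partition of unity $\beta_1,\dots,\beta_N$ subordinate to balls with the locality property. Take $\chi$ from Proposition \ref{periodic} for $\eps=1/(7N)$, and put $\chi_k(z)=\chi(kz)$ in each ball. We claim that for any $G\in C^\infty(M)$ and all large $k$,
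\[\zeta_\Q(G+\beta_i\chi_k)\le\zeta_\Q(G)+2\eps,\qquad
\zeta_\ell(G+\beta_i(1-\chi_k))\le\zeta_\ell(G)+2\eps.\]

Put $s=k^{-3/2}$, and let $\beta$ be a cutoff in the $i$-th ball equal to $1$ near $\supp\beta_i$. Then $\phi^s_{G+\beta_i\chi_k}=\phi_G^s\theta$, where $\theta$ is generated during $0\le t\le s$ by
\[(\beta_i\chi_k)\circ\phi_G^t\le\beta\,(\chi_k+Cks).\]
By locality, scaling and Proposition \ref{periodic}, for large $k$,
\[c_\Q(\theta)\le\eps s+(n+1)k^{-2}+Cks^2\le2\eps s.\]
By \eqref{shuffle}, $c_\Q((\phi_G^s\theta)^m)\le c_\Q(msG)+2\eps ms$. Letting $m\to\infty$ proves the first inequality. The second is proved in the same way.

Choose $k_1,\dots,k_N$ successively, each large with respect to the previous ones, and set $F=\sum\beta_i\chi_{k_i}$. Then $1-F=\sum\beta_i(1-\chi_{k_i})$. Both $\zeta_\Q(F)$ and $\zeta_\ell(1-F)$ are at most $2N\eps<1/3$. \qed

\section{Further directions}\label{s:further}

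Theorem \ref{flats} remains open for general four-manifolds. The argument of Section \ref{s:hofer} applies to any $M$ carrying a function as in Theorem \ref{sep}(i). The assumption $n\ge3$ is used only in Lemma \ref{cone}, where the graphs $A,B$ must fit in $S^{n-1}$. In dimension four our substitute, Lemma \ref{stalk}, produces time-dependent Hamiltonians. We do not know whether characteristics can be separated by an autonomous Hamiltonian on every closed symplectic four-manifold.

\end{document}
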